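# Compact hyperbolic Coxeter polytopes have dimension at most 16

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Tumarkin [T], completing work of Esselmann [E], classified the compact hyperbolic Coxeter $n$-polytopes with $n+3$ facets. In particular, there are none for $n>8$. For $n+k$ facets with larger $k$, the best previous results are as follows.

- The case $k=4$ is classified by Felikson–Tumarkin [FT], Burcroff [Bur], Ma–Zheng [MZ] and Mcleod [M].
- For $k=5,6,7,8,9,10$, Burcroff [Bur] proved $n\le 9,12,15,18,22,26$ respectively.
- For arbitrary $k$, Vinberg [V1] proved $n\le29$. Kolpakov [K] recently obtained $n\le17$, and $n\le15$ for arithmetic polytopes.

Examples are known only for $n\le8$ [Bug]. We improve the general bound.

**Theorem.** *There is no compact Coxeter polytope in $\mathbb H^n$ for $n\ge17$, whatever its number of facets.*

This improves the best known dimension bound for every $k\ge8$. It does not decide existence in dimensions $9$ to $16$. The proof uses neither the earlier bounds nor a computer enumeration.

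Kolpakov [K] considers a vertex farthest from a given point, and splits a tangent vector of norm less than 1 according to the components of the vertex diagram. We use this framework. The new idea is to weight each vertex by the fourth root of a modified Gram determinant. This gives one closed-form estimate for almost all edges. The few small components where the estimate is insufficient are handled by a counting argument.

Numerical bounds below are evaluations of the displayed formulas, rounded in the safe direction.

## 2. Preliminaries

Let $P\subset\mathbb H^n\subset\mathbb R^{n,1}$ be a compact Coxeter polytope. We identify facets with their outward unit normals and with the nodes of the Coxeter diagram. Put $g(x,x')=-\langle x,x'\rangle$ for $x\ne x'$, and put $b=\cos(\pi/5)=0.8090\ldots$.

Edges of the diagram are called *bonds*; "edge" refers to $P$. A bond is *heavy* if it is dotted or has label at least 5. A diagram is *heavy* if it has a heavy bond, and *light* otherwise. We use these standard facts [V2, L].

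**(F1)** $P$ is simple. A set of facets has a common face if and only if its diagram is elliptic.

**(F2)** There are no parabolic subdiagrams, and every non-elliptic subdiagram contains a Lannér diagram. A light Lannér diagram is a cycle of length 3, 4 or 5 with a bond labelled 4. Hence subdiagrams that are light forests, or have only simple bonds, are elliptic. In particular, a light tree has at most three leaves.

**(F3)** Two disjoint non-elliptic subdiagrams are joined by a bond. Otherwise there would be two orthogonal timelike vectors.

## 3. A weighted farthest vertex

For an elliptic diagram $S$ with Gram matrix $G_S$, let $\Delta(S)$ be the product of the following numbers over its components.

| Component | $\Delta$ |
|---|---|
| $A_k,\ B_2,\ D_k,\ E_k$ | $\det G$ |
| $B_k$, $k\ge3$ | $2\det G$ |
| $F_4$ | $1/3$ |
| $I_2(5)$; $\ I_2(7)$; other $I_2(m)$ with $m\ge6$ | $9/16$; $\ 0.65$; $\ 0.8$ |
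| $H_3$; $\ H_4$ | $0.45$; $\ 0.385$ |

For $p\in S$ put
$$a(S,p)=\Big(\frac{\det G_S}{\det G_{S-p}}\Big)^{1/2},\qquad \mu(S,p)=\Big(\frac{\Delta(S)}{\Delta(S-p)}\Big)^{1/4},\qquad \kappa_S(p,q)=a(S,p)\,(G_S^{-1})_{pq}.$$
Deleting a node does not increase $\Delta/\det G$, so $\mu\ge\sqrt a$.

Call $(S,p)$ *cheap* if $S=F_4$, or if $S=B_k$ with $k\ge3$ and $S-p$ contains no $B_3$. Then $\Delta/\det G$ drops by a factor of at least 2, so $\mu\ge2^{1/4}\sqrt a$.

Fix $o\in\mathbb H^n$, and let $\Sigma_v$ denote the diagram of a vertex $v$. **Choose $v$ maximizing**
$$\Delta(\Sigma_v)^{1/4}\cosh d(o,v),$$
and put $\Sigma=\Sigma_v$. Write $o=\cosh d(o,v)\,(v+z)$ with $z\perp v$, so that $|z|<1$. The *energy* $E(C)$ of a component $C$ of $\Sigma$ is the squared norm of the projection of $z$ to the span of $C$. Thus
$$\sum_C E(C)<1.\tag{1}$$

For $i\in\Sigma$, define $\omega_i\in v^\perp$ by $\langle\omega_i,j\rangle=-\delta_{ij}$ for $j\in\Sigma$. These vectors have Gram matrix $G_\Sigma^{-1}$, whose entries are nonnegative. A facet $x\notin\Sigma$ has the form
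$$x=y_x+s_xv,\qquad y_x=\sum_j g(x,j)\,\omega_j,\qquad s_x>0.$$
For distinct such facets $x,x'$ we have
$$s_x^2=|y_x|^2-1,\qquad s_xs_{x'}=g(x,x')+\langle y_x,y_{x'}\rangle.\tag{2}$$

The facets $\Sigma-i$ meet in an edge, called *edge $i$*. Its other endpoint has diagram $\Sigma-i+x$ for a unique facet $x\notin\Sigma$, and we say that $x$ *owns* $i$. Equivalently, every Lannér subdiagram of $\Sigma+x$ contains $i$.

We use the following notation for edge $i$.

- $C$ is the component of $i$ in $\Sigma$. The *far component* $D$ is the component of $x$ in $\Sigma-i+x$.
- $a=a(C,i)$, $\ \mu=\mu(C,i)\le1$, $\ a'=a(D,x)$, $\ \nu=1/\mu(D,x)$, $\ s=s_x$.
- $B=\sum_{j\in C}g(x,j)\kappa_C(i,j)$ and $B'=\sum_{p\in D}g(i,p)\kappa_D(x,p)$.
- $\ell$ is the length of the edge, $w_i=a\omega_i$ is its unit direction, and $t=t_i=\langle z,w_i\rangle$.

Clearly $E(C)\ge t^2$. The edge is *cheap* if $(D,x)$ is cheap.

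**Lemma 1.** *We have $s^2=B^2-a'^2$, $\tanh\ell=s/B$ and $\cosh\ell=B/a'=B'/a$. Moreover,*
$$t\ge\frac{\cosh\ell-\mu\nu}{\sinh\ell},\tag{3}$$
$$t\ge\frac{B-\mu\sqrt{a'}}{s}\ge\sqrt{1-\frac{4\mu^2}9}-\frac{3\mu}{8s}.\tag{4}$$
*For a cheap edge, $\mu$ may be replaced by $2^{-1/4}\mu$ in (4).*

*Suppose that $\nu\le\frac59+\frac{9\cosh\ell}{20B_0}$. This holds for $0<B_0\le B$, and for $0<B_0\le\sqrt2B$ if the edge is cheap. Then*
$$t\ge\sqrt{\varphi(\mu,B_0)},\qquad \varphi(\mu,B_0)=\Big(1-\frac{9\mu}{20B_0}\Big)^2-\Big(\frac{5\mu}9\Big)^2,\tag{5}$$
*provided the first bracket is at least the second, as it is in every use below.*

*Proof.* The component of $x$ orthogonal to $\Sigma-i$ is $Bw_i+sv$. It has squared norm $a'^2$, and it is orthogonal to the other endpoint $v\cosh\ell+w_i\sinh\ell$. This gives the identities, the last by symmetry between the endpoints.

The choice of $v$ gives $\cosh\ell-t\sinh\ell\le\mu\nu$, which is (3). For (4), use $\nu\le a'^{-1/2}$, then $\sqrt{a'}\le\frac23a'+\frac38$, then Cauchy–Schwarz.

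The stated values of $B_0$ are admissible because $\sqrt u\le\frac59+\frac9{20}u$. Finally, (5) follows from (3) and the inequality $\alpha\cosh\ell-\gamma\ge\sqrt{\alpha^2-\gamma^2}\,\sinh\ell$ for $\alpha\ge\gamma\ge0$. ∎

The right side of (3) increases with $\ell$ when $\mu\nu\cosh\ell\ge1$. This condition holds whenever we substitute a lower bound for $B'$.

Call an edge *standard* if $B_0=b/a$ is admissible, that is, if
$$\nu\le\frac59+\frac{9B'}{20b}.$$

## 4. Edges of light components

In this section $C$ is light. Put
$$\beta=aB=\sum_{j\in C} g(x,j)\,\frac{\langle\omega_i,\omega_j\rangle}{|\omega_i|^2}.$$
If $j$ has distance $d$ from $i$ in $C$, the fraction is at least $1/(d+1)$. Indeed, its values along the path from $i$ to $j$, followed by 0, form a concave sequence.

**Lemma 2.** *Let $D$ be light. Either the bond $ix$ is heavy and the edge is standard, or $i$ and $x$ lie on a Lannér cycle in $C+x$.*

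*If no bond of that cycle inside $C$ has label 4, the edge is standard, except possibly when the cycle has length 5 and $x$ is not joined to $i$. In this **pentagonal** case $B_0=0.68/a$ is admissible, and $C$ has two leaves at distance 3.*

*If $C=A_2$, then always $\beta\ge b$.*

*Proof.* A heavy bond $ix$ gives $\beta\ge b$. Otherwise $C\cup D$ is light, and (F2) gives the cycle. Suppose it has a bond $xp$ labelled 4.

If $p=i$, then $\beta\ge\frac1{\sqrt2}+\frac18>b$. If $p\ne i$ and the cycle is a triangle, then $\beta\ge\frac12+\frac1{2\sqrt2}>b$. In the remaining cases $|D|\ge3$, so the edge is cheap. Here $\beta\ge0.603$, except in the pentagonal case, where $\beta\ge0.485$. Multiplying by $\sqrt2$ gives the claimed values of $B_0$.

In the pentagonal case both neighbours of $x$ on the cycle are leaves of $C$. Otherwise there would be a light non-elliptic tree such as $\widetilde B_3$ or $\widetilde B_4$. ∎

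Now let $D$ be heavy. Number $H_3$ and $H_4$ along the path, with label 5 between nodes 1 and 2. Inverting the Gram matrices gives the following data.

| $D$ | Position of $x$ | $\kappa_D(x,\cdot)$ | $\nu\le$ |
|---|---|---|---|
| $I_2(m)$ | either | $1/\sin\frac\pi m$ at $x$; $\cot\frac\pi m$ at the other node | $1.155$ if $m=5$; $1.114$ if $m=7$; otherwise $1.058$ |
| $H_3$ | 1 | $2.802,\ 3.023,\ 1.511$ | $1.137$ |
| $H_3$ | 2 | $2.618,\ 3.236,\ 1.618$ | $1.221$ |
| $H_3$ | 3 | $2.227,\ 2.752,\ 1.902$ | $1.058$ |
| $H_4$ | 1 | all $\ge2.995$ | $1.068$ |
| $H_4$ | 2 | all $\ge3.023$ | $1.182$ |
| $H_4$ | 3 or 4 | all $\ge3.077$ | $1.100$ |

Suppose first that $i$ is not on a bond of $C$ labelled 4. Then all bonds from $i$ to $D-x$ are simple, and the possibilities fall into three groups. (A single simple bond from $i$ to $I_2(6)$ is excluded, since it gives $\widetilde G_2$.)

1. *Short edges.* The diagram $D+i$ is $H_3$ or $H_4$, and $x$ is on its heavy bond. Then $(B',\nu)$ is one of
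$$(0.688,1.155),\quad(0.850,1.155),\quad(0.755,1.137),\quad(0.809,1.221).\tag{6}$$
2. The seven diagrams (a)–(g) of Table 1.
3. All other cases. Each satisfies one of the following:
   - $\nu\le1.058$ and $B'\ge1.207$, with $B'\ge1.306$ if $i$ is joined to $x$;
   - $\nu\le1.155$ and $B'\ge1.473$;
   - $\nu\le1.221$ and $B'\ge1.511$, with $B'\ge1.618$ if $i$ is joined to $x$.

**Every edge in groups 2 and 3 is standard**, by the definition. Table 1 also gives the lower bounds (3) on $t$ for small $C$. A dash means that the case cannot occur.

**Table 1.**

| | $D+i$ | $B'$ | $\nu$ | $A_1$ | $A_2$ | $A_3$, end | $A_3$, middle |
|---|---|---|---|---|---|---|---|
| (a) | $i-x-p\overset5-q$ | 0.951 | 1.058 | – | ∗ | ∗ | 0.506 |
| (b) | $i-p\overset7-x$ | 1.038 | 1.114 | – | 0.24 | – | 0.49 |
| (c) | $i-x\overset7-p$ | 1.152 | 1.114 | 0.06 | 0.33 | 0.40 | 0.53 |
| (d) | $i\overset4-x\overset5-p$ | 1.203 | 1.155 | 0.07 | 0.325 | 0.397 | 0.53 |
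| (e) | $i-p\overset5-x-q$ | 1.309 | 1.221 | – | 0.331 | – | 0.52 |
| (f) | $i\overset5-x\overset5-p$ | 1.376 | 1.155 | 0.233 | 0.416 | 0.47 | 0.58 |
| (g) | $i-x\overset5-p-q$ | 1.401 | 1.137 | 0.269 | 0.44 | 0.49 | 0.59 |
| | group 3 | | | 0.293 | 0.42 | 0.47 | 0.58 |

In the cases marked ∗, the facet $x$ also owns the neighbour of $i$, with far component $H_4$. The last row then gives $E(C)>|C|/12$.

If $i$ is on a bond of $C$ labelled 4, the only additional pairs with $B'<1.2$ are
$$(0.973,1.155),\quad(1.068,1.137),\quad(1.144,1.221).\tag{7}$$
Every pair with $B'\ge1.2$ is standard.

For a short edge, $x$ is joined to exactly one node $p$ of $C$, in one of two ways.

- **(S1)** The bond $xp$ has label 5, and $x$ has no other neighbour in $\Sigma$. The node $p$ is a leaf at the end of an unbranched simple path of length 1 or 2 from $i$.
- **(S2)** The bond $xp$ is simple. The only other neighbour of $x$ in $\Sigma$ is a component $A_1$, joined with label 5. Either $p=i$, or $p$ is a leaf joined to $i$ by a simple bond.

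Number $A_k$ along the path, and number $B_k$ and $D_k$ starting from the end of the simple tail. Call edge 4 *long* if $B'\ge1.497$ and $\nu\le1.068$. Call edge 3 *long* if $B'\ge1.511$ and $\nu\le1.182$.

**Lemma 3.** *Let edge $i$ be short.*

*If $C=A_k$ with $k\ge3$, then, up to reversing the numbering, either $i\le3$ and edge 3 or 4 is long, or $i=3$ and $5\le k\le7$.*

*If $C=B_k$ or $D_k$ with $k\ge7$ and $2\le i\le k-3$, then $i\le3$ and edge 3 or 4 is long.*

*Proof.* In (S1) we have $p=1$. Then $x$ owns node 4, and $x$ is in position 1 of the far component $H_4$.

In (S2), the tree $C+x$ is elliptic by (F2). For $A_k$ this forces $p\le2$, or $p=3$ and $5\le k\le7$. For $B_k$ and $D_k$ it forces $p=1$. If $p\le2$, then $x$ owns node 3, and $x$ is in position 2 of the far component $H_4$. ∎

## 5. Energies of components

**Proposition 4.**

1. *If $|C|\le10$, then $E(C)\ge|C|/12$, unless $C$ is $A_1$, $A_2$, $A_3$, $I_2(5)$ or $H_3$.*
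2. *For $|C|=11$, $|C|=12$, $|C|\in\{13,14\}$ and $|C|\ge15$, the energy is at least $0.894$, $0.927$, $0.955$ and $1$ respectively.*
3. *For $A_2$, $A_3$, $I_2(5)$ and $H_3$, the energy is at least $0.0965$, $0.229$, $0.061$ and $0.089$ respectively.*

*Proof.* We use an elementary inequality. Let $0=i_0<\dots<i_r$ and $Z_0=0$, and suppose $z_1+\dots+z_{i_j}\ge Z_j$ for all $j$. If the slopes $(Z_j-Z_{j-1})/(i_j-i_{j-1})$ are nonnegative and nonincreasing, then
$$\sum_{l\le i_r}z_l^2\ \ge\ \sum_j\frac{(Z_j-Z_{j-1})^2}{i_j-i_{j-1}}.\tag{8}$$
To see this, use $z_l^2\ge2u_lz_l-u_l^2$, where $u_l$ is the relevant slope, and sum by parts.

In the usual coordinates for $A_k$, $B_k$ and $D_k$, we have $z_1+\dots+z_i=t_i/(\sqrt2a)$ and $\mu=\sqrt a$, where
$$a^2=\frac{k+1}{2i(k+1-i)}\quad(A_k),\qquad a^2=\frac1{2i}\quad(B_k,D_k;\ i\le k-3).$$

**Type $A_k$, $k\ge4$.** We estimate the first and last $\lfloor(k+1)/2\rfloor$ coordinates separately. For the first half, use node 2 if $k\le7$, and nodes $2,\dots,\lfloor(k+1)/2\rfloor$ if $k\ge8$.

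If these edges are standard, (5) and (8) give the first row below. If one is short and $k\ge7$, the long edge from Lemma 3 alone gives the second row, by (3) and (8).

| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| standard | .184 | .232 | .268 | .294 | .362 | .393 | .421 | .447 | .470 | .491 | .510 |
| long | | | | .314 | .363 | .402 | .434 | .461 | .480 | .494 | .506 |

The same bounds hold for the other half. For fixed $i$ the partial-sum bounds increase with $k$, so the last column also applies for $k>14$.

If $k=3,4,5,6$ and there is a long edge, it alone gives $E(C)\ge0.252,\ 0.344,\ 0.505,\ 0.545$ respectively.

A pentagonal edge requires $k=4$. Then $x$ has no neighbour outside the cycle, by (F2). For the two middle edges, $(\cosh\ell,\mu\nu)$ is $(1.974,1.058)$ and $(1.843,0.985)$. Both have $t\ge0.53$, so $E(C)\ge\frac65(0.53)^2>\frac13$.

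**Type $A_3$.** A short edge yields a long one, and then $E(C)>1/4$. Otherwise the middle edge is standard, so $t_2\ge0.479$ and $E(C)\ge0.229$. In this case (8) also gives
$$E(A_3)>\tfrac14\quad\text{if } \min(t_1,t_3)\ge0.37\ \text{ or }\ \max(t_1,t_3)\ge0.397.\tag{9}$$

**Type $A_2$.** If a far component is heavy, Table 1 gives the bound, except in row (b). In that row the other edge has $\nu=1$, so it has $t\ge\sqrt{1-\mu^2}>0.36$.

Let both far components be light. Since $|w_1+w_2|^2=3$, it suffices to prove $t_1+t_2\ge0.5382$. If the nodes have the same owner, they form a Lannér triangle with it. Then $s^2\ge0.47$, and (4) gives $t_1,t_2\ge0.275$.

Otherwise (2) gives $s_1s_2\ge\langle y_1,y_2\rangle\ge B_1B_2/2$, where subscripts refer to the two edges. Thus $T_i=\tanh\ell_i$ satisfy $T_1T_2\ge\frac12$. By (4), the bound $B\ge b/a$, and concavity of the fourth root,
$$t_i\ge\frac{1-0.96284\,(1-T_i^2)^{1/4}}{T_i}\ge0.4048\,T_i-\frac{0.0121}{T_i}.$$
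Hence $t_1+t_2\ge0.3806\,(T_1+T_2)\ge0.5382$.

**Types $B_k$ and $D_k$, $k\ge7$.** Use nodes $2,\dots,r$, where $r=\min(k-3,12)$. None is pentagonal. If a Lannér cycle through one of them contains the bond labelled 4 of $B_k$, then $x$ is joined to $i=k-3$ and to $k$. In that case $\beta\ge\frac12+\frac1{2\sqrt2}>b$. So these edges are standard or short.

If all are standard, (5) and (8) give:

| $r$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\sum_{l\le r}z_l\ge$ | .990 | 1.347 | 1.637 | 1.889 | 2.115 | 2.321 | 2.511 | 2.689 | 2.857 | 3.017 | 3.169 |
| $\sum_{l\le r}z_l^2\ge$ | .491 | .617 | .702 | .765 | .816 | .859 | .895 | .927 | .955 | .980 | 1.003 |

Otherwise a long edge gives $z_1+z_2+z_3\ge1.431$ or $z_1+\dots+z_4\ge1.749$. This alone gives $E(C)>0.68$, which suffices for $k\le8$. For $r\ge6$, use the long edge together with nodes $\min(r,8),\dots,r$. The resulting bounds for $r=6,7,8$ are $0.83,\ 0.87,\ 0.91$, and the later increments are unchanged. So the table's energy bounds still hold for $r\ge6$.

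**Types $D_4,D_5,D_6,E_6,E_7,E_8$.** Use the branch node, where $a^{-2}=4,6,8,12,24,60$ respectively. Its edge is standard, pentagonal or short. Apply (5) with $B_0=0.68/a$, or (3) with (6). This gives $t^2\ge0.35,\ 0.48,\ 0.56,\ 0.66,\ 0.78,\ 0.78$.

**Types $B_2,\dots,B_6$.** Use node $k-1$. Here $a^{-2}=2(k-1)$ and $\mu^4=1/\max(2,k-1)$.

If $D$ is light, a heavy bond or a Lannér cycle gives $\beta\ge b$ for $k=2$, $\beta\ge0.603$ for $k=3$, and $\beta\ge0.52$ in general. If $D$ is heavy, the edge is standard or occurs in (6) or (7). For $k=2,\dots,6$ we obtain
$$t^2\ge0.18,\ 0.252,\ 0.35,\ 0.45,\ 0.52,$$
except for short edges with $k\le3$.

In those exceptions, (S1), (S2) and (F2) show that $x$ also owns node $k$. For $k=2$ that edge has $(B',\nu)=(1.144,1.221)$, giving $t^2>0.21$. For $k=3$ it has $a^2=1/3$, $\mu^4=2/3$ and $(B',\nu)=(1.068,1.137)$ or $(2.13,1.182)$, giving $t^2>0.27$.

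**Type $F_4$.** At an end node $a=1/2$ and $\mu^4=2/3$. A short edge there would give $\widetilde F_4$. A Lannér cycle gives $\beta\ge\frac12+\frac1{2\sqrt2}$. So both end edges are standard, with $t\ge0.555$. Since $|w_1+w_4|^2=2+\sqrt2$, we get $E(C)>0.36$.

**Heavy components.** We apply (5) with $B_0=B$, using the table of $\kappa$.

In $I_2(m)$, some node is joined to its own owner. Indeed, if the owner of one node is joined only to the other, it owns both. Use such a node. For $m=6$, $m=7$ and $m\ge8$ we have $B\ge1.414,\ 1.152,\ 1.306$ respectively, and $t^2>0.17$. For $m=5$, either $B\ge1.203$ and $t^2>0.22$, or $x$ is joined to $C$ by a single simple bond. In the latter case $B\ge0.850$ and $t^2>0.061$.

In $H_3$ use node 2. Either $B\ge1.144$ and $t^2>0.252$, or $x$ is joined to $C$ by a single simple bond at node 3. In the latter case $B=b$ and $t^2>0.089$.

In $H_4$ use node 2. Then $B\ge1.511$ and $t^2>0.338$. ∎

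## 6. Deficient components

Call a component $C$ with $|C|\le10$ *deficient* if $\delta(C)=|C|/12-E(C)>0$. In each deficient component choose a node as follows:

- in $A_1$, its node, which has $t<1/\sqrt{12}$;
- in $A_2$, a node with $t<1/\sqrt8$;
- in $A_3$, an end node with $t<0.37$, which exists by (9);
- in $I_2(5)$ and $H_3$, the node used above.

*Charge* $\delta(C)$ to the owner of that node. Let $W$ be the set of charged facets. We will show that the total charge is at most $5/12$.

A facet $x\notin\Sigma$ is *weak* if $s_x<0.83$. A member $x\in W$ is *exceptional* if $x$, together with all components of $\Sigma$ joined to it, forms one of these paths:
$$\begin{array}{lll}
X_1:\ \bullet-x\overset7-\bullet & X_2:\ \bullet\overset4-x\overset5-\bullet & X_3:\ \bullet-\bullet-x\overset7-\bullet\\[2pt]
X_4:\ \bullet\overset5-x\overset5-\bullet & X_5:\ \bullet-x\overset5-\bullet-\bullet & X_6:\ \bullet-\bullet\overset4-x\overset5-\bullet\\[2pt]
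X_7:\ x\overset7-\bullet-\bullet
\end{array}$$
The other members are *ordinary*.

**Lemma 5.**

1. *An ordinary member is charged with exactly one component, its **head**. Its chosen edge has a light far component.*
2. *Every member is weak.*
3. *If the chosen edge of an ordinary member is cheap, then its head is $A_1$ and $s<0.6$.*
4. *Every charge is at most $1/6$. It is at most $1/12$ for ordinary members with head $A_1$. It is at most $0.0702$ for ordinary members with head $A_2$ or $A_3$, and for $X_4,\dots,X_7$.*
5. *If $X_1$ or $X_2$ occurs, then $|W|=1$. If $X_3$ occurs, then $|W|\le2$.*

*Proof.* (1) Suppose a chosen edge in $A_1$, $A_2$ or $A_3$ has a heavy far component. It is not short: for $A_1$ and $A_2$ this would give $\cosh\ell<1$, and $A_3$ would not be deficient. Table 1 then shows that its owner is one of $X_1,\dots,X_7$.

In $H_3$, a heavy far component gives $\cosh\ell\ge2.2$ and $\mu\nu\le1$. In $I_2(5)$ it gives either $\cosh\ell\ge1.447$ and $\mu\nu=1$, or $\cosh\ell\ge1.618$ and $\mu\nu\le1.058$. By (3), neither component would be deficient.

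So the chosen edges of an ordinary member $x$ have light far components. For each component $C$ charged to $x$, the diagram $C+x$ is heavy or contains a cycle. It therefore cannot lie in a light far component, so there is only one such $C$.

(2) Exceptional members have $s^2<0.36$ by (2). For an ordinary member with head $H_3$ we have $s<B=b$. For heads $A_1,A_2,A_3,I_2(5)$, the assumption $s\ge0.83$ and (4) would give $t>0.293,\ 0.363,\ 0.389,\ 0.425$ respectively. Each contradicts the choice of the node.

(3) For heads other than $A_1$ we have $B\ge b$. For a cheap edge, (5) with $B_0=\sqrt2b$ then gives $t^2>0.13,\ 0.16,\ 0.20,\ 0.252$ for $A_2,A_3,I_2(5),H_3$, a contradiction. For head $A_1$ and $s\ge0.6$, the cheap form of (4) gives $t>0.30$.

(4) Use Proposition 4. For $X_4$, Table 1 bounds the charge by $\frac16-2(0.233)^2$. For $X_5$ it gives $\frac14-0.269^2-0.331^2$. In $X_6$ the component $A_1$ is not deficient, since its edge has $\cosh\ell=\sqrt3\,b$ and $\nu^4=3/2$, so $t>0.29$.

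(5) Let $x$ have type $X_1$, $X_2$ or $X_3$. Then $s_x<0.249,\ 0.394,\ 0.381$ respectively. Let $L$ be the Lannér diagram formed by $x$ and its two neighbours in $\Sigma$.

If another facet $x'\notin\Sigma$ is joined to $L$, then (2) gives $s_xs_{x'}\ge\frac14,\ \frac1{2\sqrt2},\ \frac13$ respectively. So $x'$ is not weak. If $x'$ is not joined to $L$, then by (F3) every Lannér subdiagram of $\Sigma+x'$ contains a node of $\Sigma\setminus L$ adjacent to $L$. Such a node exists only for $X_3$, where it is unique, and $x'$ must be its owner. ∎

## 7. Counting the charged facets

Until Lemma 10, assume that $X_1,X_2,X_3$ do not occur.

The *heads* of an exceptional member are all components joined to it. Each head of a member is charged to it or wholly owned by it. Hence different members have different heads.

The *feet* of a member are its neighbours in $\Sigma$ outside its heads. Exceptional members have no feet. By Lemma 5(1), the feet of a member lie in distinct light components. We say that $x$ *visits* $x'$ if $x$ has a foot in a head of $x'$.

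A *pendant* is a member with head $I_2(5)$ or $H_3$. It is joined to its head by one simple bond, and no other member is joined to that head. A member has *type $B_2$* if its far component consists of itself and one foot, joined with label 4.

We record three observations.

**(O1)** Since $0.83^2<1/\sqrt2$, equation (2) shows that two members are orthogonal or joined by a simple bond. If they are joined, both have $s>0.6$, and they have no common neighbour in $\Sigma$.

**(O2)** Consider the feet of $x$, the members joined to $x$, and, if $x$ is a pendant, its neighbour in its head. These nodes are pairwise unjoined, by (O1) and (F2). Hence there are at most three of them.

**(O3)** Suppose that a foot is joined to $x$ with label 4, or is a leaf of its component lying on a bond labelled 4. Then $x$ has type $B_2$ or its chosen edge is cheap. In either case $x$ has only one foot. Indeed, a cheap edge with two feet would have $a'^2\le\frac14$ and $s^2\ge b^2-\frac14>0.36$, contrary to Lemma 5(3).

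**Lemma 6.** *Let $U\subset W$, and let $\mathcal E$ be a set of light components, none of them a head of a member of $U$. If the subdiagram on $U$ and $\mathcal E$ contains a cycle, then some $x\in U$ of type $B_2$ has its foot in $\mathcal E$ and is joined to another member of $U$.*

*Proof.* The subdiagram is light, so it contains a Lannér cycle with a bond labelled 4. That bond either joins a member to a foot, or lies in a component containing a foot. Such a component is $B_k$, since $F_4$ has no connected elliptic extension. The leaf on that bond must then be a foot of a member on the cycle.

Thus (O3) applies to some member $x$ on the cycle. Having only one foot, $x$ is joined to another member. Hence $s_x>0.6$, so its edge is not cheap. ∎

Let $K(x)$ consist of $x$ and the nodes it owns in the components containing its feet. These sets are pairwise disjoint. They are connected, because a Lannér diagram through $x$ and such a node contains the path from the foot to that node.

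**Lemma 7.** *Let $x,x'\in W$ be orthogonal, with neither visiting the other. Then exactly one component $Q$ is joined to both, and $K(x)$ is joined to $K(x')$ within $Q+x+x'$. Moreover, $Q$ is not a head.*

We then say that $x$ and $x'$ *touch in $Q$*.

*Proof.* A common component exists by (2), and it is unique by Lemma 6. Suppose that a node $c$ on the path between their feet in $Q$ is owned by neither. Then the components of $x$ and $x'$ in $\Sigma-c+x+x'$ are distinct and non-elliptic, contrary to (F3). So $K(x)$ and $K(x')$ are joined, and one of the facets, say $x$, owns its foot $i\in Q$.

Suppose $Q$ is a head of another member. It is light and not wholly owned by that member, so it is a deficient $A_2$ or $A_3$. The far component of edge $i$ contains $x$ and its head, so it is heavy. This edge is not short, as in Lemma 5(1).

Rows (b) and (e) of Table 1 are impossible because $i$ is joined to $x$. For $Q=A_2$, rows (c) and (d) would make $x$ exceptional. In every remaining case, Table 1 and (9) show that $Q$ is not deficient, a contradiction. ∎

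Three disjoint connected subsets of a forest cannot be pairwise joined. Also, a pendant of type $B_2$ has $s^2<0.23$, so it is joined to no member. Lemmas 6 and 7 therefore give:

**(O4)** Among three pairwise orthogonal members, one visits another. There are at most two pendants.

**Lemma 8.** *If $W$ contains a pendant, then $|W|\le3$.*

*Proof.* Let $x$ be a pendant, and let $h$ be its neighbour in its head. Every other member is joined to $x$, is visited by $x$, or touches $x$. By (O2), $x$ has at most two feet and joined members in total.

Suppose there are three other members. Then two of them, $x'$ and $x''$, touch $x$ in the same component $Q$. If a third member touches $x$ in $Q$, call it $q$. Otherwise $x$ has a second foot or is joined to a member; call that node $q$.

The diagram $Q+\{x,x',x'',q,h\}$ is light and connected. If it were a tree it would have four leaves, so it contains a cycle. The cycle avoids $h$. If $q$ is a foot, the cycle also avoids $q$, by the uniqueness in Lemma 7.

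By Lemma 6, $Q$ is a single node, and a member with that foot is joined to another member of this diagram. By (O1), the latter has no foot in $Q$. So it is $q$, and $q$ is joined to $x$. But then the only foot of $x$ is a component $A_1$. This gives $s_x^2<0.23$, by (2) and Lemma 5(3), contrary to (O1). ∎

**Lemma 9.** *We have $|W|\le7$. If $|W|=7$, every member has three feet. Any six members include two with three feet.*

*Proof.* Let $U\subset W$ have $m$ elements. For $x\in U$, let $f(x)$ be its number of feet, and let $d(x)$ be the number of members of $U$ joined to it.

Every pair in $U$ is joined, related by a visit, or touching. A foot in a head accounts for at most one visiting pair. A component containing $r\ge1$ feet accounts for at most $r-1$ touching pairs, since these are contacts between $r$ disjoint subtrees of a tree. No pair touches in a head. Therefore
$$\binom m2\le\sum_{x\in U}\Big(f(x)+\frac{d(x)}2\Big).$$
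By (O2), $f(x)+d(x)\le3$. This proves the first two claims.

A summand with $f(x)\le2$ is at most $5/2$, with equality only if $(f,d)=(2,1)$. Two members with two feet each cannot be joined. Otherwise, by (O1) and (O3), they and their feet would form a connected diagram with only simple bonds and two branch nodes, contrary to (F2).

Let $m=6$. If no member has three feet, all six have $(f,d)=(2,1)$, which is impossible. If exactly one has three feet, at least four others have $(f,d)=(2,1)$. These four must all be joined to the remaining member, contrary to (O2). ∎

A member with three feet has $a'^2\le\frac14$, so $s^2\ge B^2-\frac14$. By (4), the energy of its head satisfies
$$E\ge0.024\ \text{ for head }A_1,\qquad E\ge0.1165\ \text{ for head }A_2.\tag{10}$$

We now allow $X_1,X_2,X_3$ again.

**Lemma 10.** *Any $r\ge3$ components of type $A_1$ have total energy at least $0.046\,r/3$. Any six have total energy at least $0.107$.*

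*Proof.* Call a component $A_1$ *poor* if its energy is below $0.046$. The components $A_1$ joined to $X_4,X_5,X_6$ are not poor. If $X_1$, $X_2$ or $X_3$ occurs, Lemma 5(5) leaves at most two poor components. So if there are three poor components, they are the heads of distinct ordinary members, and the results of this section apply.

By (O4), two of those members are joined or related by a visit. By (2), their values $s\le s'$ satisfy $ss'\ge b/2>0.4045$. Inequality (4) reads $t\ge\frac{\sqrt5}3-\frac3{8s}$.

If $s'\ge0.71$, then $t'^2>0.046$. Otherwise $1/s+1/s'\le3.164$, so $t+t'\ge0.304$ and $t^2+t'^2>0.046$. This proves the case $r=3$, and averaging gives the general case.

Among six components, if one is not poor, the total is at least $0.046\,(1+\frac53)>0.107$. If all six are poor, Lemma 9 and (10) give at least $2(0.024)+\frac43(0.046)>0.107$. ∎

**Proposition 11.** *The total charge is at most $5/12$.*

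*Proof.* If $X_1$, $X_2$ or $X_3$ occurs, the total is at most $1/3$ by Lemma 5. If there is a pendant, Lemma 8 and (O4) bound it by $\frac16+\frac16+\frac1{12}$.

Otherwise every member has a nonnegative *credit*, defined as $1/12$ minus its charge. For an ordinary member with head $A_1$, the credit is the energy of that head. Every other member has credit at least $0.013$. By (10) and Proposition 4(3), a member with three feet has credit at least $0.024$ if its head is $A_1$, and at least $0.033$ otherwise.

There is nothing to prove if $|W|\le5$. If $|W|=7$, the total credit is at least $7(0.024)>2/12$.

Let $|W|=6$. If at least three members are ordinary with head $A_1$, Lemma 10 gives total credit at least $0.046+3(0.013)>1/12$. Otherwise at least four members have credit at least $0.013$. Each of the two members with three feet raises this estimate by at least $0.020$. The total credit is then at least $0.092>1/12$. ∎

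## 8. Proof of the theorem

Suppose $n\ge17$. If every component of $\Sigma$ has at most 10 nodes, Proposition 11 gives
$$\sum_C E(C)\ge\frac{n-5}{12}\ge1,$$
contrary to (1).

So some component has $k\ge11$ nodes. By Proposition 4(2) and (1), $k\le14$. The other components have $r=n-k\ge17-k$ nodes in total. Proposition 4 and Lemma 10 bound their total energy $R$ as follows.

- If $r\ge3$, then $R\ge0.046$. Indeed, there is a component other than $A_1$, or there are three components $A_1$.
- If $r\ge5$, then $R\ge0.076$. Five components $A_1$ suffice. A component $I_2(5)$ and three further nodes give $0.107$. Any other component gives at least $0.089$.
- If $r\ge6$, then $R\ge0.107$. Six components $A_1$ suffice, as does one component with at least four nodes. Otherwise a component with two or three nodes gives $0.061$, and the remaining nodes give $0.046$.

For $k\in\{13,14\}$, $k=12$ and $k=11$, the total energy is therefore at least
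$$0.955+0.046,\qquad 0.927+0.076,\qquad 0.894+0.107$$
respectively. Each exceeds 1, contrary to (1). ∎
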